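\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\U}{\mathcal U}
\newcommand{\Lone}{\mathcal L_1}
\newcommand{\Dy}{\mathcal D}
\newcommand{\id}{\mathrm{id}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{The isomorphism class of $\ell_1$ is Borel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the separable Banach spaces isomorphic to $\ell_1$ form a Borel set, answering a question of Godefroy. So do the spaces isomorphic to a complemented subspace of $L_1[0,1]$. The corresponding index sets of computable Banach spaces are hyperarithmetical. The main step is a structure theorem: starting from any $\Lone$-space, finitely many applications of $X\mapsto X^{**}/X$ produce a space isomorphic to a complemented subspace of some $L_1(\sigma)$.
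\end{abstract}
\maketitle

\section{Introduction}

Separable Banach spaces can be coded as the points of a standard Borel space, and every isomorphism class is then an analytic set \cite{Bos}. The class is Borel when, informally, the space can be recognized without searching for an isomorphism.

\subsection*{What was known}
The class of $\ell_2$ is Borel, by Kwapie\'n's theorem \cite{Bos}. Godefroy \cite{G2} proved that the class of $\ell_p$ is Borel for $1<p<\infty$; see also \cite{GS}. The class of $L_p[0,1]$ is not Borel for $1<p<\infty$, $p\ne2$ \cite{BRS,Bos}. Kurka \cite{Ku} proved that the class of $c_0$ is not Borel.

For $\ell_1$, the \emph{isometric} problem is understood. The isometry class is $F_{\sigma\delta}$-complete, by C\'uth, Dole\v zal, Doucha and Kurka \cite{CDDK2}, and its index set is arithmetical, by Brown, McNicholl and Melnikov \cite{BMM}. Whether the \emph{isomorphism} class is Borel has remained open. Smith \cite{Sm} records it as open in June 2026, referring to Godefroy \cite[Problem 3.2]{G1}, and also leaves open its analogue for Lipschitz-free spaces.

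One difficulty is Lindenstrauss's example \cite{Li,LP}. The kernel of a quotient map from $\ell_1$ onto $L_1[0,1]$ is an $\Lone$-subspace of $\ell_1$ that is not complemented in its bidual. So no property inherited by infinite-dimensional subspaces singles out $\ell_1$ among the $\Lone$-spaces. One has to detect the existence of a projection, and this is on its face an analytic condition.

\subsection*{What is new}
Scalars are real, and $L_1=L_1[0,1]$. An \emph{$L$-space} is a space isometric to $L_1(\sigma)$ for some measure $\sigma$.

\begin{theorem}\label{thm:main}
The following classes of separable Banach spaces are Borel:
\begin{enumerate}
\item the spaces isomorphic to $\ell_1$;
\item the spaces isomorphic to a complemented subspace of $L_1$.
\end{enumerate}
In the coding by seminorms (Section \ref{sec:coding}), both are lightface $\Delta^1_1$.
\end{theorem}

This rests on the next result, which needs no separability. Write $QX=X^{**}/X$, and let $\kappa_X:X\to X^{**}$ and $q_X:X^{**}\to QX$ be the canonical maps.

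\begin{theorem}\label{thm:finite}
Let $M$ be an $L$-space. Let $j:X\to M$ and $R:M\to X^{**}$ be operators with $\|j\|\le1$ and $Rj=\kappa_X$. If $n\ge0$ is an integer with $n+1>\|q_XR\|$, then $Q^nX$ is complemented in its bidual and is isomorphic to a complemented subspace of an $L$-space. In particular, for every $\Lone$-space $X$ this holds for all large $n$.
\end{theorem}

\begin{corollary}\label{cor:main}
\leavevmode
\begin{enumerate}
\item The set of indices of computable Banach spaces isomorphic to $\ell_1$ is hyperarithmetical. So is the index set of the class in Theorem \ref{thm:main}(2).
\item The metrics on $\N$ whose Lipschitz-free space is isomorphic to $\ell_1$ form a Borel set.
\item For $E=\ell_1$ and for $E=L_1$, the complemented subspaces of $E$ form a Borel set in the Effros space of closed subspaces of $E$.
\item Either the isomorphism class of $L_1$ is Borel, or $L_1$ has uncountably many pairwise non-isomorphic complemented subspaces.
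\end{enumerate}
\end{corollary}

We do not compute the Borel ranks in Theorem \ref{thm:main}, and we do not decide whether the class of $L_1$ itself is Borel.

\subsection*{The idea}
Our argument has a loose parallel in McNicholl's proof \cite{McN} that $\ell_p$ is not computably categorical for $p\ne2$. Following Pour-El and Richards \cite{PR}, he divides the mass of a unit vector between one coordinate and a tail that cannot be effectively located. He then uses the principle of Banach and Lamperti \cite{La} that the norm detects disjoint supports. This makes the division of mass intrinsic, so that it can be read off from any isometry.

We also divide mass, for $p=1$, with the tail at infinity. An element of the bidual of an $L$-space $M$ splits canonically into a part in $M$ and a part disjoint from $M$, and the two masses add exactly. McNicholl splits once; we split $n+1$ times, in successive biduals. Each of the resulting $n+1$ pieces controls a representative of the \emph{same} obstruction to complementation. Their total mass is bounded independently of $n$, so the average representative has norm $O(1/n)$. An obstruction with a representative of norm less than $1$ vanishes.

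Theorem \ref{thm:finite} lets us replace ``there exists a projection'' by ``every operator from $L_1$ into certain quotients of $L_1$ lifts''. We show that the latter condition is coanalytic. Souslin's theorem then gives Theorem \ref{thm:main}.

For the homological view of Banach spaces behind the argument, see \cite{Wo,CCG}. Theorem \ref{thm:finite} was also suggested by an analogy with the Benson--Goodearl theorem on periodic flat modules \cite{BG}. No homological machinery is needed below.

\section{Notation and quoted results}

Operators are bounded and linear. A space $X$ is a \emph{retract} of $Z$ if $\id_X$ factors through $Z$, that is, if $X$ is isomorphic to a complemented subspace of $Z$. Let $\U$ be the class of retracts of $L$-spaces.

A space $X$ is an \emph{$\Lone$-space} if there is $C$ such that every finite-dimensional subspace of $X$ lies in a finite-dimensional subspace $F\subseteq X$ that is $C$-isomorphic to $\ell_1^{\dim F}$. Finite-dimensional spaces, including $\{0\}$, count as $\Lone$-spaces.

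Write $DX=X^{**}$. For $T:X\to Y$ put $DT=T^{**}$, and let $QT:QX\to QY$ be the induced operator. Thus
\begin{equation}\label{eq:nat}
(DT)\kappa_X=\kappa_YT,\qquad (QT)q_X=q_Y(DT),\qquad \|QT\|\le\|DT\|=\|T\|.
\end{equation}
Both $D$ and $Q$ respect identities, sums and compositions of operators. Hence they preserve retracts and finite direct sums. Moreover, $D$ preserves short exact sequences and commutes isometrically with finite $\ell_1$-sums.

We use five classical facts.

\begin{enumerate}
\item[(F1)] If $M$ is an $L$-space, then $DM$ is an $L$-space in which $\kappa_MM$ is a projection band (Kakutani; see \cite[Sections 1.b, 1.c]{LT}). Consequently $QM$, being isometric to the complementary band, is an $L$-space. The band projection gives $\pi_M:DM\to M$ with $\pi_M\kappa_M=\id$ and
\begin{equation}\label{eq:mass}
\|z\|=\|\pi_Mz\|+\|q_Mz\|\qquad(z\in DM).
\end{equation}

\item[(F2)] Every separable subspace of an $L$-space lies in a separable closed sublattice, which is again an $L$-space. Every separable $L$-space is a retract of $L_1$. See \cite[Section 1.b]{LT}.

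\item[(F3)] $X$ is an $\Lone$-space if and only if $DX\in\U$ \cite{LP,LR}.

\item[(F4)] An exact sequence $0\to X\to Z\to Y\to0$ of Banach spaces splits if $X$ is complemented in its bidual and $Y$ is an $\Lone$-space. This is Lindenstrauss's lifting principle \cite{Li,KP}.

\item[(F5)] A space is isomorphic to $\ell_1$ if and only if it is an infinite-dimensional retract of $L_1$ with the Radon--Nikod\'ym property (Lewis and Stegall \cite{LS}; see also \cite[Chapter IV]{DU}).
\end{enumerate}

\begin{lemma}\label{lem:U}
The class $\U$ is closed under retracts, finite direct sums, $D$ and $Q$. Every member of $\U$ is an $\Lone$-space and is complemented in its bidual. The separable members of $\U$ are exactly the retracts of $L_1$.
\end{lemma}

\begin{proof}
Closure under retracts and finite sums is clear. Closure under $D$ and $Q$ follows from (F1). Members of $\U$ are therefore $\Lone$-spaces by (F3).

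Suppose $\id_X=BA$ with $A:X\to M$, $B:M\to X$ and $M$ an $L$-space. Then $B\pi_M(DA)$ is a left inverse of $\kappa_X$. If $X$ is separable, (F2) lets us replace $M$ first by a separable sublattice containing $AX$, and then by $L_1$.
\end{proof}

\section{Iterated bidual quotients}

It is classical that $QDY$ and $DQY$ are isomorphic. We need an explicit isomorphism.

\begin{lemma}\label{lem:alpha}
For every Banach space $Y$ there is an invertible operator $\alpha_Y:QDY\to DQY$ such that
\begin{equation}\label{eq:alpha}
\alpha_Y(Q\kappa_Y)=\kappa_{QY},\qquad q_{QY}\,\alpha_Y=-Qq_Y.
\end{equation}
\end{lemma}

\begin{proof}
Consider the two embeddings $a=\kappa_{DY}$ and $b=D\kappa_Y$ of $DY$ into $D^2Y$, and the operator $\rho=(\kappa_{Y^*})^*:D^2Y\to DY$. The identity $(\kappa_Z)^*\kappa_{Z^*}=\id_{Z^*}$ holds for every $Z$. Taking $Z=Y^*$ gives $\rho a=\id$. Taking $Z=Y$ and passing to adjoints gives $\rho b=\id$.

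The operator $u=q_{DY}:D^2Y\to QDY$ is onto with kernel $a(DY)$. Since $D$ is exact, $v=Dq_Y:D^2Y\to DQY$ is onto with kernel $b(DY)$. As $(a\rho-\id)a=0$ and $(b\rho-\id)b=0$, there are operators $\alpha:QDY\to DQY$ and $\beta:DQY\to QDY$ with
\[
\alpha u=v(a\rho-\id),\qquad \beta v=u(b\rho-\id).
\]
Then
\[
\beta\alpha u=u(b\rho-\id)(a\rho-\id)=u(\id-a\rho)=u,
\]
and symmetrically $\alpha\beta v=v$. Hence $\beta=\alpha^{-1}$.

By \eqref{eq:nat},
\[
(Q\kappa_Y)q_Y=ub,\qquad va=\kappa_{QY}q_Y,\qquad q_{QY}v=(Qq_Y)u.
\]
In particular $q_{QY}va=0$. Therefore
\begin{gather*}
\alpha(Q\kappa_Y)q_Y=\alpha ub=v(a-b)=va=\kappa_{QY}q_Y,\\
q_{QY}\alpha u=q_{QY}v(a\rho-\id)=-q_{QY}v=-(Qq_Y)u.
\end{gather*}
Since $q_Y$ and $u$ are onto, $\alpha_Y=\alpha$ satisfies \eqref{eq:alpha}.
\end{proof}

Call an operator $A:QY\to QY$ \emph{admissible for $Y$} if there is an operator $\theta:DY\to DY$ with
\[
\theta\kappa_Y=\kappa_Y,\qquad q_Y\theta=Aq_Y.
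\]
These are the representatives of the obstruction mentioned in the introduction.

\begin{lemma}\label{lem:adm}
\leavevmode
\begin{enumerate}
\item The operators admissible for $Y$ form a convex set.
\item If $A$ is admissible for $Y$, then $QA$ is admissible for $QY$.
\item If some $A$ with $\|A\|<1$ is admissible for $Y$, then $Y$ is complemented in its bidual.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take the same convex combination of the witnesses $\theta$.

(2) Let $\theta$ be a witness for $A$, and put $\theta'=\alpha_Y(Q\theta)\alpha_Y^{-1}$. By \eqref{eq:alpha},
\begin{gather*}
\theta'\kappa_{QY}=\alpha_YQ(\theta\kappa_Y)=\alpha_Y(Q\kappa_Y)=\kappa_{QY},\\
q_{QY}\theta'=-Q(q_Y\theta)\alpha_Y^{-1}=-(QA)(Qq_Y)\alpha_Y^{-1}=(QA)q_{QY}.
\end{gather*}

(3) Since $\id-\theta$ vanishes on $\kappa_YY$, we have $\id-\theta=sq_Y$ for some operator $s:QY\to DY$. Then $q_Ys=\id-A$, which is invertible. So $s(\id-A)^{-1}$ is a right inverse of $q_Y$, and $\ker q_Y$ is complemented.
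\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Put $\lambda=\|q_XR\|$ and
\[
Y_k=Q^kX,\qquad M_k=Q^kM,\qquad j_k=Q^kj:Y_k\to M_k.
\]
Each $M_k$ is an $L$-space by (F1). Abbreviate $\kappa_k=\kappa_{Y_k}$, $q_k=q_{Y_k}$ and $\pi_k=\pi_{M_k}$.

\emph{Step 1: the factorization persists, with the same bound.}
Define $R_k:M_k\to DY_k$ by $R_0=R$ and $R_{k+1}=\alpha_{Y_k}(QR_k)$. We claim that
\begin{equation}\label{eq:Rk}
R_kj_k=\kappa_k,\qquad \|q_kR_k\|\le\lambda.
\end{equation}
This holds for $k=0$. If it holds for $k$, then \eqref{eq:alpha} gives
\[
R_{k+1}j_{k+1}=\alpha_{Y_k}(Q\kappa_k)=\kappa_{k+1},\qquad q_{k+1}R_{k+1}=-Q(q_kR_k).
\]
So it holds for $k+1$. Note that the norm of $\alpha_{Y_k}$ does not enter.

\emph{Step 2: one admissible operator at each level.}
Let
\[
\theta_k=R_k\pi_k(Dj_k):DY_k\to DY_k.
\]
Then $\theta_k\kappa_k=R_k\pi_k\kappa_{M_k}j_k=\kappa_k$. So $\theta_k$ induces an operator $A_k$ on $Y_{k+1}=QY_k$ with $A_kq_k=q_k\theta_k$, and $A_k$ is admissible for $Y_k$. For $z\in DY_k$, \eqref{eq:Rk} and \eqref{eq:nat} give
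\[
\|A_kq_kz\|\le\lambda\|\pi_k(Dj_k)z\|,\qquad j_{k+1}q_kz=q_{M_k}(Dj_k)z.
\]
Applying the mass identity \eqref{eq:mass} to $(Dj_k)z\in DM_k$, we get
\begin{equation}\label{eq:split}
\lambda\|j_{k+1}q_kz\|+\|A_kq_kz\|\le\lambda\|(Dj_k)z\|.
\end{equation}

\emph{Step 3: the total mass stays bounded.}
For $k<m$, the operator $Q^{m-1-k}A_k$ acts on $Y_m$. We claim that for every $m\ge0$,
\begin{equation}\label{eq:total}
\lambda\|j_my\|+\sum_{k<m}\|(Q^{m-1-k}A_k)y\|\le\lambda\|y\|\qquad(y\in Y_m).
\end{equation}
For $m=0$ this follows from $\|j\|\le1$.

Assume it for $m$. It says that the operator
\[
y\longmapsto\bigl(\lambda j_my,\ ((Q^{m-1-k}A_k)y)_{k<m}\bigr)
\]
from $Y_m$ into $M_m\oplus_1Y_m\oplus_1\dots\oplus_1Y_m$ has norm at most $\lambda$. Its second adjoint has the same norm. Hence, for $z\in DY_m$,
\[
\lambda\|(Dj_m)z\|+\sum_{k<m}\|(DQ^{m-1-k}A_k)z\|\le\lambda\|z\|.
\]
Let $y=q_mz$. Bound the first term from below by \eqref{eq:split}. For the other terms use $q_m(DQ^{m-1-k}A_k)z=(Q^{m-k}A_k)y$. The result is
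\[
\lambda\|j_{m+1}y\|+\|A_my\|+\sum_{k<m}\|(Q^{m-k}A_k)y\|\le\lambda\|z\|.
\]
Taking the infimum over all $z$ with $q_mz=y$ gives \eqref{eq:total} for $m+1$.

\emph{Step 4: averaging.}
By Lemma \ref{lem:adm}(2), each operator $Q^{n-k}A_k$ with $0\le k\le n$ is admissible for $Y_n$. By Lemma \ref{lem:adm}(1), so is
\[
A=\frac1{n+1}\sum_{k=0}^nQ^{n-k}A_k.
\]
Inequality \eqref{eq:total} with $m=n+1$ gives $\|A\|\le\lambda/(n+1)<1$. By Lemma \ref{lem:adm}(3) there is $P:DY_n\to Y_n$ with $P\kappa_n=\id$. Then $PR_nj_n=\id$, so $Y_n$ is a retract of the $L$-space $M_n$.

Finally, if $X$ is an $\Lone$-space, then $\kappa_X$ factors through an $L$-space by (F3). After rescaling the two factors we have $\|j\|\le1$.
\end{proof}

\section{From projections to liftings}

We now pass from biduals to separable spaces. The next lemma is a form of Schanuel's lemma.

\begin{lemma}\label{lem:step}
Let $X$ be a separable $\Lone$-space. There is an exact sequence $0\to X\to L_1\to W\to0$ in which $W$ is an $\Lone$-space and a retract of $L_1\oplus QX$.
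\end{lemma}

\begin{proof}
By (F3), $\kappa_X$ factors through an $L$-space. By (F2) we may take this space to be $L_1$. So there are $j:X\to L_1$ and $R:L_1\to DX$ with $Rj=\kappa_X$. In particular $j$ is an isomorphic embedding. Let $w:L_1\to W=L_1/jX$ be the quotient map.

Put $S=\pi_{L_1}(Dj):DX\to L_1$, so that $S\kappa_X=j$. The operators $\id-SR$ and $q_XR$ vanish on $jX$, and $wS$ vanishes on $\kappa_XX$. Hence there are operators $t:W\to L_1$, $b:W\to QX$ and $c:QX\to W$ with
\[
\id-SR=tw,\qquad q_XR=bw,\qquad wS=cq_X.
\]
Then $(wt+cb)w=w(\id-SR)+wSR=w$. So $wt+cb=\id_W$, and $W$ is a retract of $L_1\oplus QX$.

It follows that $DW$ is a retract of $DL_1\oplus DQX$. By Lemma \ref{lem:alpha}, $DQX$ is isomorphic to $QDX$, which lies in $\U$ because $DX$ does. Thus $DW\in\U$, and $W$ is an $\Lone$-space by (F3).
\end{proof}

A \emph{resolution} of a separable $\Lone$-space $X$ is a sequence of exact sequences
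\[
0\longrightarrow X_k\longrightarrow L_1\xrightarrow{\ w_k\ }X_{k+1}\longrightarrow0\qquad(k\ge0)
\]
in which $X_0=X$ and every $X_k$ is an $\Lone$-space. All the $X_k$ are separable.

Call an operator $w:L_1\to Y$ \emph{good} if every operator $T:L_1\to Y$ can be written as $T=wS$ for some operator $S:L_1\to L_1$.

\begin{proposition}\label{prop:char}
A separable $\Lone$-space $X$ is a retract of $L_1$ if and only if, in every resolution of $X$, every $w_k$ is good.
\end{proposition}

\begin{proof}
Suppose $X$ is a retract of $L_1$, and take any resolution. If $X_k\in\U$, then the $k$th sequence splits, by Lemma \ref{lem:U} and (F4). So $w_k$ has a right inverse. Hence $w_k$ is good and $X_{k+1}\in\U$. By induction, every $w_k$ is good.

Conversely, use Lemma \ref{lem:step} to build a resolution in which each $X_{k+1}$ is a retract of $L_1\oplus QX_k$. Assume that all its maps $w_k$ are good. By Theorem \ref{thm:finite} there is $n$ with $Q^nX_0\in\U$. For $k<n$, the space $Q^{n-k-1}X_{k+1}$ is a retract of
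\[
Q^{n-k-1}L_1\oplus Q^{n-k}X_k.
\]
By induction and Lemma \ref{lem:U}, $Q^{n-k}X_k\in\U$ for $0\le k\le n$. In particular $X_n\in\U$, so $X_n$ is a retract of $L_1$.

Now descend from $n$ to $0$. Suppose $X_{k+1}$ is a retract of $L_1$, say $\id=BA$ with $A:X_{k+1}\to L_1$ and $B:L_1\to X_{k+1}$. Since $w_k$ is good, $B=w_kS$ for some $S$. Then $SA$ is a right inverse of $w_k$, so $\ker w_k$ is complemented in $L_1$. Hence $X_k$ is a retract of $L_1$. After $n$ steps we reach $X_0=X$.
\end{proof}

\section{A finitary test for lifting}

The definition of ``good'' still asks for the existence of an operator $S$. We remove this quantifier by weak compactness and an exhaustion argument.

Let $\Dy_n$ be the partition of $[0,1)$ into dyadic intervals of length $2^{-n}$. Let $\mathcal S$ be the countable set of rational-valued dyadic step functions. For operators $w,T:L_1\to Y$ and $K\in\N$, let $\Lambda_K(w,T)$ be the following statement.

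\begin{quote}
For every rational $\varepsilon>0$ there is $N\in\N$ such that for every $n$ there are $g_I\in\mathcal S$ $(I\in\Dy_n)$ satisfying \eqref{eq:test}.
\end{quote}
\begin{equation}\label{eq:test}
\|g_I\|_1\le K|I|,\qquad \sum_{I\in\Dy_n}|g_I|\le N\ \text{a.e.},\qquad \sum_{I\in\Dy_n}\|T\one_I-wg_I\|<\varepsilon.
\end{equation}

\begin{lemma}\label{lem:test}
An operator $w:L_1\to Y$ is good if and only if there is $K\in\N$ such that $\Lambda_K(w,T)$ holds for every $T:L_1\to Y$ with $\|T\|\le1$.
\end{lemma}

\begin{proof}
Suppose $w$ is good. Apply the open mapping theorem to the surjection $S\mapsto wS$ between the spaces of operators. This gives $K$ such that every $T$ with $\|T\|\le1$ equals $wS$ for some $S$ with $\|S\|\le K$. Fix such $T$ and $S$.

The functions $\sum_{I\in\Dy_n}|S\one_I|$ increase with $n$ and have integrals at most $K$. So their supremum $G$ is integrable. Given $\varepsilon$, choose $N$ with $\|w\|\int_{\{G>N\}}G<\varepsilon$. For every $n$, the functions
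\[
g_I=\one_{\{G\le N\}}\,S\one_I\qquad(I\in\Dy_n)
\]
satisfy \eqref{eq:test}. Replace them by their conditional expectations on one sufficiently fine dyadic partition, and then round the values towards $0$ to sufficiently close rationals. This preserves the first two inequalities, and also the third, which is strict. So $\Lambda_K(w,T)$ holds.

Conversely, let $K$ be as in the statement and let $\|T\|\le1$.

\emph{Step 1: a lifting with small average error.}
Fix a rational $\varepsilon>0$, and take $N$ and $(g_I^n)_{I\in\Dy_n}$ as in \eqref{eq:test}. For $J\in\Dy_m$ and $n\ge m$ put
\[
h_J^n=\sum_{I\in\Dy_n,\ I\subseteq J}g_I^n.
\]
Then $|h_J^n|\le N$ and $\|h_J^n\|_1\le K|J|$. The set $\{h:|h|\le N\}$ is weakly sequentially compact in $L_1$. So, along a diagonal subsequence, $h_J^n$ converges weakly to some $h_J$ for every dyadic $J$.

We have $\|h_J\|_1\le K|J|$, and $h_J=h_{J'}+h_{J''}$ when $J',J''$ are the halves of $J$. Hence $S_\varepsilon\one_J=h_J$ defines an operator on $L_1$ with $\|S_\varepsilon\|\le K$. Put $U=T-wS_\varepsilon$. The triangle inequality and weak lower semicontinuity of the norm give
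\[
\sum_{J\in\Dy_m}\|U\one_J\|\le\varepsilon\qquad\text{for every }m.
\]

\emph{Step 2: small error on a large set.}
The functions
\[
u_m=\sum_{J\in\Dy_m}\frac{\|U\one_J\|}{|J|}\one_J
\]
form a submartingale with $0\le u_m\le\|U\|$. So they converge in $L_1$ to some bounded $u\ge0$. We have $\int u\le\varepsilon$, and $\|U\one_J\|\le\int_Ju$ for every dyadic $J$. Thus $\|Uf\|\le\int|f|u$, first for dyadic step functions and then for all $f\in L_1$.

The set $E_\varepsilon=\{u\le1/2\}$ has measure at least $1-2\varepsilon$. For $f$ supported in $E_\varepsilon$,
\[
\|Tf-wS_\varepsilon f\|\le\tfrac12\|f\|_1.
\]

\emph{Step 3: gluing over disjoint supports.}
Take $\varepsilon_i=2^{-i}$. The sets $E_{\varepsilon_i}$ cover $[0,1]$ up to a null set. Choose disjoint measurable $F_i\subseteq E_{\varepsilon_i}$ with the same union, and put
\[
Sf=\sum_iS_{\varepsilon_i}(\one_{F_i}f).
\]
Since $\sum_i\|\one_{F_i}f\|_1=\|f\|_1$, we get $\|S\|\le K$ and $\|T-wS\|\le1/2$.

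By homogeneity, every $T:L_1\to Y$ admits $S$ with $\|S\|\le K\|T\|$ and $\|T-wS\|\le\|T\|/2$. Apply this repeatedly to the remainder and sum the resulting series. This gives an exact lifting of $T$, of norm at most $2K\|T\|$.
\end{proof}

\section{Proof of Theorem \ref{thm:main} and its corollary}\label{sec:coding}

\subsection*{Codes}
We use the coding of \cite{CDDK1}. Let $V$ be the rational vector space of finitely supported rational sequences, and let $\mathcal P\subseteq\R^V$ be the closed set of seminorms on $V$. For $\mu\in\mathcal P$, let $X_\mu$ be the completion of $V/\ker\mu$. Every separable Banach space is isometric to some $X_\mu$. The computable Banach spaces of \cite{PR,McN} are those given by computable $\mu$.

The choice of coding does not affect Borelness. On Bossard's space of closed subspaces of $C(2^{\N})$ there are Borel maps $d_i$ such that $(d_i(X))_i$ is dense in $X$ \cite[Theorem 12.13]{Ke}. The formula
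\begin{equation}\label{eq:code}
\mu_X(v)=\Bigl\|\sum_iv_id_i(X)\Bigr\|
\end{equation}
defines a Borel map into $\mathcal P$ that preserves isometry types. So it suffices to work in $\mathcal P$.

As usual, a condition on codes is \emph{arithmetical} if it is built from inequalities between computable real functions of the codes, using Boolean operations and number quantifiers. It is $\Sigma^1_1$ if it results from an arithmetical condition by existential quantification over codes or sequences of codes. A set is $\Delta^1_1$ if both it and its complement are $\Sigma^1_1$. A reader interested only in Borelness may read ``Borel'' for ``arithmetical'' and ``analytic'' for ``$\Sigma^1_1$''.

Fix the natural computable codes for $\ell_1$ and $L_1$. For $L_1$, the unit vectors of $V$ list the indicators of the dyadic intervals, so $V$ represents $\mathcal S$.

An operator $T:X_\mu\to X_\nu$ is coded by a function $t:V\times\N\to V$ with $\|Tv-t(v,i)\|\le2^{-i}$. Being the code of an operator is arithmetical. Indeed, it says that
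\[
\nu(t(v,i)-t(v,i'))\le2^{-i}+2^{-i'}
\]
for all $v,i,i'$, and that the limits are rationally linear in $v$ and have norm at most a constant times $\mu(v)$. Norms of rational combinations of vectors such as $v$, $Tv$ and $STv$ are iterated limits of values of the seminorms. So inequalities between such norms are arithmetical. In particular, so are the conditions $\|T\|\le1$, $ST=\id$ and $ST=0$.

For $T:L_1\to X$, its \emph{dyadic martingale} is the sequence
\[
f_n^T=\sum_{I\in\Dy_n}\frac{T\one_I}{|I|}\,\one_I\in L_1([0,1];X).
\]
The space $X$ has the Radon--Nikod\'ym property if and only if $(f_n^T)$ is Cauchy in $L_1([0,1];X)$ for every $T$ \cite[Chapters III and V]{DU}.

\begin{lemma}\label{lem:arith}
The following conditions are arithmetical in the codes of the spaces and operators involved.
\begin{enumerate}
\item $X$ is infinite-dimensional.
\item $X$ is an $\Lone$-space.
\item The sequence $0\to X\xrightarrow{j}L_1\xrightarrow{w}Y\to0$ is exact.
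\item $\Lambda_K(w,T)$ holds (uniformly in $K$).
\item The dyadic martingale of $T:L_1\to X$ is Cauchy in $L_1([0,1];X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) This says that for each $m$ there are $y_1,\dots,y_m\in V$ with $\sum|a_i|\le\|\sum a_iy_i\|$ for all rational $a_i$.

(2) Borelness is known \cite{GS,CDDK2}; we give the formula. There should be $C\in\N$ such that, for every finite $F\subseteq V$ and rational $\varepsilon>0$, there are $m\ge0$ and $y_1,\dots,y_m\in V$ with
\[
\sum|a_i|\le\Bigl\|\sum a_iy_i\Bigr\|\le C\sum|a_i|\quad\text{for all rational }a_i,
\]
and with each $v\in F$ within $\varepsilon$ of the rational span of the $y_i$.

An $\Lone$-space satisfies this, by a small perturbation of its local $\ell_1^m$-bases. Conversely, suppose it holds, and let $E\subseteq X$ be finite-dimensional. Fix a basis $(e_r)$ of $E$ and biorthogonal functionals $e_r^*\in X^*$. The condition supplies a subspace $H$ that is $C$-isomorphic to some $\ell_1^m$, and vectors $h_r\in H$ with $\sum_r\|e_r^*\|\,\|h_r-e_r\|\le1/2$. The operator $Ux=x+\sum_re_r^*(x)(h_r-e_r)$ is invertible and maps $E$ into $H$. So $U^{-1}H$ contains $E$ and is $3C$-isomorphic to $\ell_1^m$.

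(3) By the open mapping theorem, exactness is equivalent to the following: $wj=0$, the range of $w$ is dense, and for some $C\in\N$,
\[
\|x\|\le C\|jx\|\quad(x\in X),\qquad \dist(f,jX)\le C\|wf\|\quad(f\in L_1).
\]
All of these can be tested on the countable dense sets.

(4) Every quantifier in $\Lambda_K$ ranges over integers, rationals or finite tuples from $\mathcal S$.

(5) Each norm $\|f_n^T-f_m^T\|$ is a finite sum of norms $\|Tg\|$ with $g\in\mathcal S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mathcal C$ be the set of $\mu\in\mathcal P$ such that $X_\mu$ is a retract of $L_1$. It is $\Sigma^1_1$: membership asks for operators $A:X_\mu\to L_1$ and $B:L_1\to X_\mu$ with $BA=\id$.

By Lemma \ref{lem:U}, Proposition \ref{prop:char} and Lemma \ref{lem:test}, a code $\mu\in\mathcal P$ lies outside $\mathcal C$ if and only if one of the following holds.
\begin{itemize}
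\item $X_\mu$ is not an $\Lone$-space.
\item There are a resolution of $X_\mu$, an integer $k$, and a sequence of operators $T_K:L_1\to X_{k+1}$ $(K\in\N)$ such that, for every $K$, we have $\|T_K\|\le1$ and $\Lambda_K(w_k,T_K)$ fails.
\end{itemize}
A resolution is coded by a sequence of seminorms and two sequences of operator codes. By Lemma \ref{lem:arith}, the first alternative is arithmetical and the second is $\Sigma^1_1$. So $\mathcal C$ is $\Delta^1_1$.

Let $\mathcal E$ be the set of $\mu$ such that $X_\mu$ is isomorphic to $\ell_1$. It is $\Sigma^1_1$: membership asks for two mutually inverse operators. By (F5), a code $\mu$ lies outside $\mathcal E$ if and only if one of the following holds.
\begin{itemize}
\item $\mu\notin\mathcal C$.
\item $X_\mu$ is finite-dimensional.
\item There is $T:L_1\to X_\mu$ whose dyadic martingale is not Cauchy.
\end{itemize}
Each alternative is $\Sigma^1_1$. So $\mathcal E$ is $\Delta^1_1$.

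Thus $\mathcal C$ and $\mathcal E$ are both analytic and coanalytic. By Souslin's theorem \cite[Theorem 14.11]{Ke}, they are Borel.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
(1) The set of indices $e$ that compute a seminorm $\mu_e\in\mathcal P$ is arithmetical, and $\mu_e$ is computed uniformly from $e$. Substitute $\mu_e$ into the $\Sigma^1_1$ definitions above. This shows that both index sets are $\Delta^1_1$ subsets of $\N$. By Kleene's theorem they are hyperarithmetical.

(2) There is a continuous map sending a metric on $\N$ to a code of the Lipschitz-free space over its completion \cite[Section 2]{Sm}. Take the preimage of $\mathcal E$.

(3) By Lemma \ref{lem:U} and (F4), a closed subspace $Y\subseteq E$ is complemented if and only if $Y$ is a retract of $L_1$ and $E/Y$ is an $\Lone$-space. A code for $Y$ is a Borel function of $Y$, as in \eqref{eq:code}. Fix a dense sequence $(f_i)$ in $E$. Then $v\mapsto\dist(\sum v_if_i,Y)$ is a code for $E/Y$, and it too is a Borel function of $Y$. Now apply Theorem \ref{thm:main}(2) and Lemma \ref{lem:arith}(2).

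(4) Suppose $\mathcal C$ consists of countably many isomorphism classes. The complement of the class of $L_1$ is then the union of the Borel set $\mathcal P\setminus\mathcal C$ and countably many analytic sets. So the class of $L_1$ is both analytic and coanalytic, and hence Borel.
\end{proof}

\end{document}
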